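\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}[proposition]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sm}{\setminus}
\newcommand{\bs}{\mathbin{\natural}}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Exotic PSC 4-manifolds]{Exotic $4$-manifolds with uniformly positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

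\begin{abstract}
We construct a simply connected open $4$-manifold with uncountably many smooth structures, each of which carries a complete metric of uniformly positive scalar curvature. They are distinguished by an invariant built from framed instanton homology with $\Z/2$ coefficients, which positive scalar curvature does not force to vanish.

We also show that the number of smooth structures carrying such a metric can be arbitrarily large on the interior of a compact simply connected $4$-manifold, and on a closed orientable $4$-manifold, even within one smooth $s$-cobordism class.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Whether a $4$-manifold carries a metric of positive scalar curvature (PSC) depends on its smooth structure. For closed manifolds this is a consequence of Seiberg--Witten theory \cite{Wit94}; see \cite{KS25} for a recent discussion. For open manifolds, Chodosh--Maximo--Mukherjee \cite{CMM24} proved that uncountably many exotic $\R^4$'s have no complete metric with scalar curvature $R\geq1$, and that every tame open $4$-manifold can be resmoothed so as to have none. Further obstructions were found by Chen \cite{Che26}.

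These results rule smooth structures out, and they raise the possibility that the curvature condition singles one out. For $\R^4$ this is part of a question asked in \cite{CWY10} and \cite[Question 1.5]{CMM24}. For $\R^4$ with uniformly positive isotropic curvature and bounded geometry it is a theorem of Huang \cite{Hua16}. The problem is hard to test, because the invariants that usually detect exotic structures are killed by positive scalar curvature. For instance, end Floer homology vanishes in the presence of a complete metric with $R\geq 1$ \cite[Theorem 1.7]{CMM24}.

Our main result is that, among simply connected open $4$-manifolds, uniqueness fails as badly as it can.

\begin{theorem}\label{thm:uncountable}
There is a simply connected open topological $4$-manifold with one end that has continuum many pairwise non-diffeomorphic smooth structures, each of which admits a complete Riemannian metric with scalar curvature $R\geq1$.
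\end{theorem}

We know of no earlier example of even two homeomorphic, non-diffeomorphic simply connected $4$-manifolds that both have complete PSC metrics. The manifold in Theorem \ref{thm:uncountable} has infinitely generated second homology, but the phenomenon already occurs for tame manifolds:

\begin{theorem}\label{thm:tame}
For every $n\geq1$ there are mutually homeomorphic compact simply connected smooth $4$-manifolds $W_0,\dots,W_n$ with connected boundary whose interiors are pairwise non-diffeomorphic and admit complete metrics with $R\geq1$ and a cylindrical end.

There are also $n+1$ mutually homeomorphic, pairwise non-diffeomorphic closed PSC $4$-orbifolds, each with exactly two singular points and simply connected regular part.
\end{theorem}

\subsection{On closed manifolds}
Non-orientable exotic pairs with positive scalar curvature can be assembled from circle sums of $\mathbb{RP}^4$, and are detected by Pin bordism (cf.\ \cite{HKT94}). In contrast, homeomorphic closed orientable $4$-manifolds are stably diffeomorphic \cite{Gom84}. Gauge theory has been used to separate PSC \emph{metrics} on a fixed smooth manifold \cite{Rub01,KPT26}. We use it to separate arbitrarily many PSC \emph{smooth structures} that surgery theory cannot tell apart.

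\begin{theorem}\label{thm:closed}
For every $n$ there are $n$ closed oriented smooth $4$-manifolds that are mutually homeomorphic and smoothly $s$-cobordant, are pairwise non-diffeomorphic, and all admit metrics of positive scalar curvature.
\end{theorem}

The examples are explicit: remove a circle from $L(m,1)\times S^1$, take the double, and blow up once. They have $b_2=3$ and fundamental group $\Z/m\times(\Z*\Z)$. For $m=31$ one obtains three smooth structures.

Our arguments need a non-trivial fundamental group, either in the manifold or at infinity, so they do not settle the following.

\begin{question}
Does some exotic $\R^4$ admit a complete metric with $R\geq1$? Can a closed simply connected $4$-manifold have two non-diffeomorphic PSC smooth structures?
\end{question}

\subsection{Outline of techniques}
The simply connected examples are built around one manifold $Q$, obtained by cutting out the singular point of a del Pezzo surface with an $E_8$ singularity. Its intersection form is that of $\CP^2$, and it has a PSC metric with product boundary. We also construct negative definite PSC manifolds with the same lens space boundary and different intersection forms. A boundary sum with $Q$ makes the forms indefinite and the manifolds homeomorphic. Unlike a sum with $\CP^2$, it does not erase the gauge theoretic information in the definite pieces.

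For one copy of $Q$ this is visible from the adjunction inequality for $b^+=1$, in the spirit of Friedman--Morgan \cite{FM88}. For infinitely many copies we need an invariant that is multiplicative under boundary sums and does not vanish on $Q$, although $Q$ is PSC and has $b^+>0$. It comes from the $2$-torsion in the framed instanton homology of the Poincar\'e sphere, found by Bhat \cite{Bha23}; see \cite{LY25,GME25} for more on the mod $2$ theory of surgeries. We then pass to a limit along an exhaustion, an idea taken from Gadgil \cite{Gad10}.

For Theorem \ref{thm:closed}, the homotopy class of the deleted circle gives a unit modulo $m$, similar to the bias invariant used by Kreck--Schafer \cite{KS84}. Surgery shows that after one blow-up the unit can be multiplied by any square without changing the homeomorphism type. The adjunction inequality in an $m$-fold cover shows that this cannot always be done smoothly.

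\subsection{Organization}
Section \ref{sec:overview} collects known results. Section \ref{sec:tame} constructs the building blocks and proves Theorem \ref{thm:tame}. Section \ref{sec:instanton} defines the instanton invariant, and Section \ref{sec:uncountable} proves Theorem \ref{thm:uncountable}. Section \ref{sec:closed}, which depends only on Section \ref{sec:overview}, proves Theorem \ref{thm:closed}. Manifolds are oriented throughout, and codimension zero embeddings preserve orientation.

\section{Overview of known results}\label{sec:overview}

Call a compact manifold \emph{PSC-collared} if it has a PSC metric that is a product near the boundary.

\begin{lemma}\label{lem:psc}
The class of PSC-collared $4$-manifolds is closed under gluing along boundary components, connected sum, and boundary connected sum. Suppose that $M^4$ is exhausted by compact domains $\emptyset=\Omega_0\subset\Omega_1\subset\cdots$, each in the interior of the next, such that every $\Omega_j\sm\inte\Omega_{j-1}$ is PSC-collared. Then $M$ has a complete metric with $R\geq1$.
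\end{lemma}

\begin{proof}
Any two PSC metrics on a closed oriented $3$-manifold are joined by a path of PSC metrics \cite{BK19} (see also \cite{Mar12}). Traversing the path slowly gives a PSC metric on a cylinder \cite{GL80}, which allows gluing. Connected sums are treated in \cite{GL80} and boundary connected sums in \cite{Gaj87}.

For the last assertion we may thus assume that the metrics on consecutive pieces induce the same metric $g_j$ on $\partial\Omega_j$. Rescale each piece so that $R\geq2$. Join consecutive pieces by cylinders $dt^2+f(t)^2g_j$ of length at least $1$, where $f$ moves monotonically between the two scale factors. The scalar curvature of such a cylinder is $f^{-2}R_{g_j}-6f''/f-6(f'/f)^2$, which is at least $1$ if $f$ varies slowly enough.
\end{proof}

We use the following form of Freedman's classification.

\begin{theorem}[{Boyer \cite[Theorem 0.7, Proposition 0.8]{Boy86}}]\label{thm:boyer}
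Let $W,W'$ be compact simply connected smooth $4$-manifolds whose boundaries are identified with the same rational homology sphere $Y$. Suppose that an isometry $H_2(W)\to H_2(W')$ induces the identity on
\[
H_2(W)^*/H_2(W)=H_1(Y)=H_2(W')^*/H_2(W').
\]
Then the identity of $Y$ extends to a homeomorphism $W\to W'$.
\end{theorem}

The next result extends the Thom conjecture, proved by Kronheimer--Mrowka \cite{KM94}.

\begin{theorem}[Li--Liu \cite{LL95}]\label{thm:adj}
Let $(Z,\omega)$ be a closed symplectic $4$-manifold with $b^+=1$ and canonical class $K_Z$. If a class $v$ with $v^2\geq0$ and $\omega\cdot v>0$ is represented by a smoothly embedded connected surface of genus $g\geq1$, then $2g-2\geq v^2+K_Z\cdot v$.
\end{theorem}

When $b^+=1$, the non-zero classes of non-negative square form two cones, and $\omega\cdot v>0$ says that $v$ lies in the same cone as $\omega$. Recall also that reflection in the class of an embedded sphere of square $-1$ or $-2$ is induced by a diffeomorphism supported near the sphere \cite{FM88}.

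\section{Exotic uniformly PSC tame \texorpdfstring{$4$}{4}-manifolds}\label{sec:tame}

\subsection{The building blocks}
Let $X_n$ denote the trace of $n$-surgery on the right-handed trefoil, that is, $B^4$ with an $n$-framed $2$-handle attached along this knot.

\begin{lemma}\label{lem:Q}
There is a compact simply connected PSC-collared $4$-manifold $Q$ whose boundary is the Poincar\'e sphere, with $H_2(Q)=\Z h$ and $h^2=1$, such that:
\begin{enumerate}
\item[(a)] $h$ is represented by an embedded torus, and $Q$ embeds in a rational surface $\widehat S$ in which this torus is a complex curve;
\item[(b)] $Q$ embeds in $X_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider
\[
S=\{z^2=y^3+x_0x_1^5\}\subset\mathbb P(1,1,2,3),
\]
where the coordinates are $[x_0:x_1:y:z]$. This surface misses the singular points of the ambient space. Its only singular point is $o=[1:0:0:0]$, which is of type $E_8$, the cone on the Poincar\'e sphere. Let $Q$ be the complement of a small open cone neighborhood of $o$.

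Since $-K_S=\mathcal O(1)$ is ample, the orbifold version of Yau's theorem \cite{Fau19} gives a K\"ahler orbifold metric on $S$ with positive Ricci curvature. The Gromov--Lawson construction \cite{GL80} of a cylindrical end at $o$ is invariant under the local group. Hence $Q$ is PSC-collared.

The open set $\{x_1\neq0\}\subset S$ is $\C^2$ with coordinates $y,z$. Its complement in $S\sm\{o\}$ is a smooth curve isomorphic to $\C$. Thus $Q$ is simply connected, and $H_2(Q)\cong\Z$ by the Thom isomorphism. The curve $\{x_0=x_1\}$ is a smooth elliptic curve of square $1$ missing $o$, so its class $h$ is a generator. This proves (a), with $\widehat S$ the minimal resolution of $S$.

The curve $\Gamma=\{x_0=0\}$ is rational, has square $1$, and has the cusp $z^2=y^3$ as its only singularity. It therefore has a neighborhood diffeomorphic to $X_1$. As $\lambda\to\infty$, the automorphisms $[x_0:\lambda^6x_1:\lambda^{10}y:\lambda^{15}z]$ expand any neighborhood of $o$ to exhaust $S\sm\Gamma$. So they move $Q$ into any neighborhood of $\Gamma$, which proves (b).
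\end{proof}

Now fix an odd integer $p\geq5$ and an integer $b$ with $0\leq4b<p$. Let $e_1,\dots,e_p$ be the standard basis of $H_2(\#^p\CPb)$. Take a line in each of the first $p-4b$ summands and a conic in each of the next $b$. Their connected sum is a sphere $\Sigma_b$ of square $-p$, missing the last $3b$ summands, in the class
\[
\sigma_b=e_1+\dots+e_{p-4b}+2(e_{p-4b+1}+\dots+e_{p-3b}).
\]
Let $N(p,b)$ be the exterior of $\Sigma_b$. Identifying the oriented normal bundles of the spheres $\Sigma_b$ identifies the boundaries $\partial N(p,b)$ with one lens space, independent of $b$.

\begin{lemma}\label{lem:N}
The manifold $N(p,b)$ is simply connected and PSC-collared, and its second homology is $\sigma_b^\perp$. Every permutation of $e_1,\dots,e_{p-4b}$ is induced by a diffeomorphism supported in the interior of $N(p,b)$.
\end{lemma}

\begin{proof}
For $i\leq p-4b$, a second line $\ell_i$ in the $i$th summand meets $\Sigma_b$ once. So the meridian of $\Sigma_b$ is null-homotopic in the exterior, which is therefore simply connected. The homology follows from the exact sequence of the pair. Tubing $\ell_i$ to $-\ell_j$ along an arc in $\Sigma_b$ gives a sphere in $N(p,b)$ in the class $e_i-e_j$. Reflection in this class is the transposition of $e_i$ and $e_j$.

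The exterior of a line is a ball. The exterior of a conic is a disk bundle over $\mathbb{RP}^2$. It is PSC-collared: take a submersion metric over the round $\mathbb{RP}^2$ whose totally geodesic fibers are very small capped cylinders.

The exterior of a connected sum of two spheres is the union of their exteriors along fibered solid tori in the boundary circle bundles. Equivalently, it is obtained by gluing the two exteriors to a circle bundle over the complement of three balls in $S^3$. This base is PSC-collared by \cite{GL80}. Choose a connection that is a product near the boundary and shrink the fibers. By O'Neill's formula the total space is PSC-collared. Now use induction and Lemma \ref{lem:psc}.
\end{proof}

Set $W(p,b)=Q\bs N(p,b)$. This is a simply connected PSC-collared manifold, and its boundary is independent of $b$.

\begin{proposition}\label{prop:homeo}
There is a homeomorphism $W(p,0)\to W(p,b)$ that is the identity on the boundary.
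\end{proposition}

\begin{proof}
The lattice $H_2(W(p,b))$ is the orthogonal complement of the primitive vector $\sigma_b$ in the unimodular lattice $I=\Z h\oplus\Z e_1\oplus\dots\oplus\Z e_p$. Its dual is $I/\Z\sigma_b$. Up to a universal sign, the map from the dual to $H_1(\partial W(p,b))$ sends $x$ to $x\cdot\sigma_b$ times the meridian. By Theorem \ref{thm:boyer}, it suffices to find an isometry of $I$ taking $\sigma_0$ to $\sigma_b$.

Apply in turn the reflections in the classes $h+e_1+e_2-e_3$ and $h+e_1-e_4-e_5$, both of square $-2$. They give
\[
e_1+e_2+e_3+e_4+e_5\longmapsto -h+2e_3+e_4+e_5\longmapsto e_1+2e_3.
\]
Performing this move $b$ times, together with permutations of the $e_i$, takes $\sigma_0$ to $\sigma_b$.
\end{proof}

\subsection{Distinguishing the interiors}

\begin{proof}[Proof of Theorem \ref{thm:tame}]
Let $p=4n+1$ and $W_b=W(p,b)$ for $0\leq b\leq n$. These are homeomorphic by Proposition \ref{prop:homeo}. Attaching a half-cylinder to $W_b$ and rescaling gives the required metric.

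We claim that $\pm h$ are the only classes of square $1$ represented by embedded tori in $\inte W_b$. Let $v=dh-\sum n_ie_i$ be such a class, with $d>0$. Regard the torus as lying in the rational surface $Z=\widehat S\#p\CPb$, which contains $W_b$. Since $h$ is the class of an elliptic curve, $K_Z\cdot h=-1$. After reflections in some of the $e_i$, Theorem \ref{thm:adj} gives $0\geq1-d+\sum|n_i|$. Therefore
\[
d^2-1=\sum n_i^2\leq(d-1)^2,
\]
so $d=1$ and $v=h$.

A diffeomorphism $\inte W_b\to\inte W_{b'}$ preserves orientation, since the common signature is non-zero. By the claim it preserves the orthogonal complement of $h$. In $H_2(W_b)$ this complement is $H_2(N(p,b))$, which has exactly $6b$ vectors of square $-1$. Hence $b=b'$.

For the orbifolds, consider the interior connected sums $Q\#N(p,b)$. They are obtained from the $W_b$ by attaching a $3$-handle along the same sphere in the boundary, so they are homeomorphic. The argument just given shows that their interiors are pairwise non-diffeomorphic. They are PSC-collared, and as in Lemma \ref{lem:psc} we may take the metrics on their two boundary components to be round. Cap these off with finite quotients of a smoothly capped round cylinder.
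\end{proof}

\section{An invariant of open manifolds via instanton homology}\label{sec:instanton}

\subsection{Framed instanton homology}
Write $\F=\Z/2$. Let $I^\#(Y;\lambda)$ be the framed instanton homology, with coefficients in $\F$, of a closed connected $3$-manifold $Y$ with the $SO(3)$-bundle whose $w_2$ is dual to the $1$-cycle $\lambda$ \cite{KM11,Sca15}. We omit $\lambda$ when it is empty. A connected cobordism with a bundle and a framed arc joining the base points induces a linear map, and these maps respect composition. We have $I^\#(S^3)=\F$.

Let $\Omega$ be a compact connected $4$-manifold with connected non-empty boundary, and take a bundle on it with $w_2=w\in H^2(\Omega;\F)$. Deleting a ball gives a cobordism from $S^3$, and hence an element
\[
\Phi(\Omega,w)\in I^\#(\partial\Omega;\lambda).
\]
The ball and the arc can be isotoped into a collar, so their choice does not matter. Whether $\Phi(\Omega,w)$ vanishes depends only on the class $w$.

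Call $\Omega$ \emph{admissible} if $\partial\Omega$ is an $\F$-homology sphere. In this case
\[
H^2(\Omega;\F)=H^2(\Omega,\partial\Omega;\F)=H_2(\Omega;\F),
\]
and we use bundles trivialized over the boundary. The elements $\Phi(\Omega,w)$ then all lie in the same group $I^\#(\partial\Omega)$, and $\Phi(\Omega,\phi^*w)=\Phi(\Omega,w)$ for every diffeomorphism $\phi$ supported in the interior.

We use the following standard facts, for which see \cite[Corollary 1.4, Theorem 2.1 and \S7]{Sca15} and \cite[\S5]{KM11}.

\begin{enumerate}
\item[(I1)] If $\Omega\subset\inte\Omega'$, then $\Phi(\Omega',w)$ is the image of $\Phi(\Omega,w|_\Omega)$ under a linear map. If both domains are admissible, this map depends on $w$ only through its restriction to $\Omega'\sm\inte\Omega$.
\item[(I2)] There is an isomorphism $I^\#(Y\#Y')\cong I^\#(Y)\otimes I^\#(Y')$ under which, for admissible domains, $\Phi(\Omega\bs\Omega',w\oplus w')=\Phi(\Omega,w)\otimes\Phi(\Omega',w')$.
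\item[(I3)] $I^\#(Y)$ is $\Z/4$-graded, with $I^\#(S^3)$ in degree $0$. For simply connected admissible $\Omega$, the element $\Phi(\Omega,w)$ has degree $b^+(\Omega)+2w^2$.
\item[(I4)] The dimension of $I^\#(Y;\lambda)$ does not depend on the orientation of $Y$. It is at least $|H_1(Y)|$ if $Y$ is a rational homology sphere, and it is zero for the non-trivial bundle on $S^1\times S^2$.
\item[(I5)] For a knot $J\subset S^3$, an integer $n$, and any bundles on the surgeries $S^3_n(J)$ and $S^3_{n+1}(J)$, there is an exact triangle
\[
\cdots\to I^\#(S^3)\to I^\#(S^3_n(J);\lambda)\to I^\#(S^3_{n+1}(J);\lambda')\to I^\#(S^3)\to\cdots.
\]
The maps are induced by the usual $2$-handle cobordisms with suitable bundles. The first cobordism is the punctured trace of $n$-surgery, and the second attaches a handle along a $(-1)$-framed meridian of $J$.
\end{enumerate}

In (I5) there are two choices of bundles up to isomorphism, since exactly one of $n,n+1$ is even. We need one more result, which has no analogue over $\mathbb Q$ or in Heegaard Floer homology.

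\begin{theorem}[Bhat \cite{Bha23}; see also Li--Ye \cite{LY25}]\label{thm:bhat}
The framed instanton homology of the Poincar\'e sphere has dimension greater than $1$ over $\F$.
\end{theorem}

\subsection{Computations}
Let $L_n$ be $n$-surgery on the unknot, and let $C_n:L_n\to L_{n+1}$ be the second cobordism in (I5).

\begin{lemma}\label{lem:unknot}
\leavevmode
\begin{enumerate}
\item[(a)] If $\Omega$ is $\#^k\CPb$ minus a ball, then $\Phi(\Omega,w)\neq0$ if and only if $w=0$.
\item[(b)] For $n\geq1$ and any bundle on $C_n$, the induced map is injective. Moreover $\dim I^\#(L_n)=n$.
\item[(c)] If $\Omega$ contains an embedded sphere of square $2$, then $\Phi(\Omega,w)=0$ for all $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) we may assume $k=1$ by (I2). If $w\neq0$ then $\Phi(\Omega,w)$ has degree $2$, so it vanishes. Apply (I5) to the unknot, with $n=0$ and the non-trivial bundle on $S^1\times S^2$. The third cobordism is $\CPb$ minus two balls, and it induces an isomorphism. So $\Phi(\Omega,w)\neq0$ for some $w$, which must be $0$.

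By (I5) and induction, $\dim I^\#(L_n;\lambda)\leq n$ for $n\geq1$, and equality holds by (I4). Thus, for $n\geq1$ and both choices of bundles, the first map of the triangle is zero and the second is injective. We have $H^2(C_n;\F)=\F$. The two triangles realize both elements, as their bundles differ on the boundary. This proves (b).

In the same way, the first maps of the two triangles with $n=2$ show that $\Phi$ vanishes for both bundles on the disk bundle over $S^2$ of Euler number $2$. Now (c) follows from (I1).
\end{proof}

\begin{proposition}\label{prop:Q}
There is a class $x\in H^2(Q;\F)$ with $\Phi(Q,x)\neq0$.
\end{proposition}

\begin{proof}
Apply (I5) to the right-handed trefoil $J$ for $n=1,2,3,4$, with trivial bundles on the surgeries. If the first map vanished in all four triangles, then
\[
\dim I^\#(S^3_5(J))=\dim I^\#(S^3_1(J))+4.
\]
But $S^3_5(J)$ is $L_5$ up to orientation and $S^3_1(J)$ is the Poincar\'e sphere. This would contradict Theorem \ref{thm:bhat} and Lemma \ref{lem:unknot}(b). So $\Phi(X_n,w)\neq0$ for some $n\geq1$ and some $w$.

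By Lemma \ref{lem:unknot}(a) and the composition law, the invariant of $X_n\#(n-1)\CPb$ with the class $w\oplus0$ is also non-zero. Sliding the $2$-handle of $X_n$ over the $n-1$ exceptional spheres shows that this manifold contains $X_1$. By Lemma \ref{lem:Q}(b) it contains $Q$, and the assertion follows from (I1).
\end{proof}

\subsection{The invariant}
Let $M$ be an open $4$-manifold that has an exhaustion by admissible domains. Our invariant records how many bundles have the same relative invariant as a given one.

\begin{definition}\label{def:r}
Let $\cS(M)$ be the set of $w\in H^2(M;\F)$ such that $\Phi(\Omega,w)\neq0$ for every admissible $\Omega\subset M$. The \emph{multiplicity} $\mu(w)\in\{1,2,\dots,\infty\}$ of $w\in\cS(M)$ is the number of classes $w'$ such that, for some admissible $\Omega\subset M$,
\[
w'=w\ \text{ on }M\sm\inte\Omega\qquad\text{and}\qquad\Phi(\Omega,w')=\Phi(\Omega,w).
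\]
For an integer $k\geq1$, let $\cV_k(M)$ be the span of $\{w\in\cS(M):\mu(w)\leq k\}$, and set
\[
r_M(k)=\dim\cV_k(M)/\cV_1(M).
\]
For a compact admissible $\Omega$, let $\cS(\Omega)=\{w:\Phi(\Omega,w)\neq0\}$, let $\mu(w)$ be the number of $w'$ with $\Phi(\Omega,w')=\Phi(\Omega,w)$, and define $\cV_k(\Omega)$ and $r_\Omega$ in the same way.
\end{definition}

The function $r_M$ is invariant under orientation-preserving diffeomorphisms. By (I1), non-vanishing passes to smaller domains, and the relation between $w$ and $w'$ passes to larger ones. So $\cS(M)$ and $\mu$ can be computed from any one admissible exhaustion.

\section{Uncountably many uniformly PSC smooth structures}\label{sec:uncountable}

\begin{lemma}\label{lem:rN}
Let $p\geq7$ be odd, $b\in\{0,1\}$, and $N=N(p,b)$. Then:
\begin{enumerate}
\item[(a)] $0\in\cS(N)$ and $\mu(0)=1$;
\item[(b)] $r_N(k)=0$ for $k<p-4$;
\item[(c)] $r_N(2^p)=p-1$ if $b=0$, and $r_N(2^p)\leq p-4$ if $b=1$.
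\end{enumerate}
\end{lemma}

\begin{proof}
Since $p$ is odd, $N$ is admissible. Identify $H^2(N;\F)=H_2(N;\F)$ with the orthogonal complement of $\sigma_b$ in $\F^p$. This consists of the vectors whose first $p-4b$ coordinates have sum zero. The manifold $N$ lies in $\#^p\CPb$ minus a ball. Extend bundles trivially over the complement of $N$. By (I1) and Lemma \ref{lem:unknot}(a), some linear functional on $I^\#(\partial N)$ takes the value $1$ on $\Phi(N,0)$ and the value $0$ on $\Phi(N,w)$ for every $w\neq0$. This proves (a).

If $b=1$, the last three coordinates correspond to $\CPb$ summands of $N$, so they vanish for every $w\in\cS(N)$. Hence $\cS(N)$ lies in a subspace of dimension $p-4$. This proves (c) for $b=1$.

Suppose that $w\in\cS(N)$ has a non-zero entry among its first $p-4b$ coordinates. These coordinates are not all equal, since their sum is zero and their number is odd. By Lemma \ref{lem:N}, permuting them does not change $\Phi(N,w)$, so $\mu(w)\geq p-4b$. Apart from such classes and $0$, the set $\cS(N)$ has at most one element if $b=1$, and none if $b=0$. Together with (a), this shows that every multiplicity is either $1$ or at least $p-4$, which proves (b). It also shows that $\cV_1(N)=0$ if $b=0$.

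It remains to show that $\cS(N)$ is all of $H^2(N;\F)\cong\F^{p-1}$ when $b=0$. The sphere $\Sigma_0$ is obtained from a line in $\CPb$ by blowing up $p-1$ of its points. Blowing up a point on a sphere of square $-n$ turns its neighborhood into the plumbing of two disk bundles, of Euler numbers $-n-1$ and $-1$. The exterior of the sphere grows by the complement of the first disk bundle in this plumbing, which is $C_n$. So
\[
N(p,0)=B^4\cup C_1\cup\dots\cup C_{p-1},
\]
and $\Phi(N,w)\neq0$ for all $w$ by Lemma \ref{lem:unknot}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uncountable}]
Choose odd integers $p_j\geq7$ with $p_{j+1}-4>2^{p_j}$. Given a sequence $\epsilon=(\epsilon_j)_{j\geq1}$ of zeros and ones, put $N_j=N(p_j,\epsilon_j)$ and
\[
\Omega_1=Q\bs N_1,\qquad
\Omega_{j+1}=\bigl(\Omega_j\cup\partial\Omega_j\times[0,1]\bigr)\bs(Q\bs N_{j+1}),\qquad
M_\epsilon=\bigcup_j\Omega_j.
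\]
Each $\Omega_j$ is simply connected and admissible, so $M_\epsilon$ is simply connected and has one end. It has a complete metric with $R\geq1$ by Lemmas \ref{lem:psc}, \ref{lem:Q} and \ref{lem:N}. The homeomorphisms of Proposition \ref{prop:homeo} are the identity on the boundary, so they fit together to show that all the $M_\epsilon$ are homeomorphic.

We compute the invariant of $M=M_\epsilon$. Write a class $w\in H^2(M;\F)$ as a sequence $(x_j,y_j)_{j\geq1}$ with $x_j\in H^2(Q;\F)$ and $y_j\in H^2(N_j;\F)$. By (I2),
\[
\Phi(\Omega_j,w)=\bigotimes_{i\leq j}\Phi(Q,x_i)\otimes\Phi(N_i,y_i).
\]
So $w\in\cS(M)$ if and only if $x_j\in\cS(Q)$ and $y_j\in\cS(N_j)$ for all $j$. Every element of $\cS(Q)$ has multiplicity $1$, since by (I3) the invariants of the two bundles on $Q$ have different degrees. Over $\F$, two non-zero pure tensors are equal only if their factors are equal. Therefore
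\begin{equation}\label{eq:mu}
\mu(w)=\prod_j\mu(y_j)\qquad\text{for }w\in\cS(M).
\end{equation}
Let $x$ be as in Proposition \ref{prop:Q}. By Lemma \ref{lem:rN}(a), the class $w_0=(x,0)_{j\geq1}$ lies in $\cS(M)$ and has multiplicity $1$.

We claim that
\begin{equation}\label{eq:V}
\cV_k(M)=\cV_1(M)+\bigoplus_j\cV_k(N_j).
\end{equation}
If $y\in\cS(N_j)$ has $\mu(y)\leq k$, then $y=(w_0+y)-w_0$ lies in $\cV_k(M)$. Conversely, suppose that $w\in\cS(M)$ has $\mu(w)\leq k$. By \eqref{eq:mu}, all the $y_j$ have multiplicity at most $k$, and only finitely many have multiplicity greater than $1$. Replacing those by $0$ gives an element of $\cS(M)$ of multiplicity $1$. This proves \eqref{eq:V}.

By \eqref{eq:mu} again, the $N_j$-component of any element of $\cV_1(M)$ lies in $\cV_1(N_j)$. So the two terms on the right of \eqref{eq:V} intersect in $\bigoplus_j\cV_1(N_j)$, and
\begin{equation}\label{eq:r}
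r_M(k)=\sum_jr_{N_j}(k).
\end{equation}

Suppose that $\epsilon$ and $\epsilon'$ first differ at the index $j$, and take $k=2^{p_j}$ in \eqref{eq:r}. The terms before the $j$th agree. The terms after it vanish by Lemma \ref{lem:rN}(b). The $j$th terms differ by Lemma \ref{lem:rN}(c). So there is no orientation-preserving diffeomorphism $M_\epsilon\to M_{\epsilon'}$.

Finally, $M_{\epsilon'}$ contains a sphere of square $-2$, so $\cS(-M_{\epsilon'})$ is empty by Lemma \ref{lem:unknot}(c). Since $w_0\in\cS(M_\epsilon)$, there is no orientation-reversing diffeomorphism either.
\end{proof}

\section{Exotic closed PSC \texorpdfstring{$4$}{4}-manifolds}\label{sec:closed}

\subsection{The construction}
Fix an odd integer $m\geq17$. Let $G=\Z/m$ act on $S^3\subset\C^2$ by scalars, and put $L=S^3/G$. The image $a\subset L$ of the circle $\{z_2=0\}$ generates $\pi_1(L)=G$. For a positive integer $u$ prime to $m$, the torus knot
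\[
\widetilde\gamma_u=\bigl\{2^{-1/2}(e^{i(u+m)\theta},e^{iu\theta}):\theta\in\R\bigr\}
\]
is $G$-invariant and links $\{z_2=0\}$ exactly $u$ times. Its image $\gamma_u\subset L$ represents $a^u$. Let $O_u$ be the exterior of $\gamma_u\times\{\mathrm{pt}\}$ in $L\times S^1$, and let
\[
Y_u=(O_u\cup_\partial-O_u)\,\#\,\CPb
\]
be the blown-up double. The double is obtained from two copies of $L\times S^1$ by a connected sum and a surgery on a circle. Hence $Y_u$ admits a PSC metric \cite{GL80}. It has signature $-1$, and by van Kampen's theorem its fundamental group is
\[
\pi=G\times\langle s,t\rangle,
\]
where $\langle s,t\rangle$ is the free group on the $S^1$ factor $s$ and its mirror image $t$.

Cut $Y_u$ along a slice $L\times\{\mathrm{pt}\}\subset O_u$ and along its mirror image. The result $V_u$ has fundamental group $G$. Its boundary consists of $L\times\{1\}$, $L\times\{0\}$ and their mirror images, with orientation signs $+,-,-,+$ in this order.

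The exterior of a circle in $S^4$ is $S^2\times D^2$. So capping off the four boundary spheres of the universal cover $\widetilde V_u$ gives
\[
Z=(S^2\times S^2)\,\#\,m\CPb.
\]
Let $\Lambda=H_2(Z)=H_2(\widetilde V_u)$, which we also identify with $H^2(\widetilde V_u)$. It has a basis $F,F',e_g$ ($g\in G$). Here $F,F'$ are the sphere factors, with $F\cdot F'=1$ and $F$ the meridian sphere of $\widetilde\gamma_u$, and the $e_g$ are the exceptional classes. The group $G$ permutes the $e_g$. It fixes $F$ and $F'$, since it has odd order and preserves their span. Put $E=\sum e_g$. The invariant sublattice is $\Lambda^G=\langle F,F',E\rangle$, and the norms $\sum_g gv$ form the subgroup $\langle mF,mF',E\rangle$. We write
\[
\widehat\Lambda=\Lambda^G/\text{norms}=(\Z/m)F\oplus(\Z/m)F'.
\]

\subsection{Constructing homeomorphisms}
Since $H^3(G)=0$, there is an exact sequence
\[
0\to H^2(G)\to H^2(V_u)\to\Lambda^G\to0.
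\]
Identify $H^2(L)$ with $\Z/m$ using the class dual to $a$. Restriction to the boundary maps $H^2(V_u)$ to $(\Z/m)^4$, and maps $H^2(G)$ onto the diagonal $\Delta$. It therefore induces a homomorphism $\Lambda^G\to(\Z/m)^4/\Delta$. A norm lifts to a class transferred from $\widetilde V_u$, and such a class vanishes on the boundary because $H^2(S^3)=0$. So we obtain
\[
\rho_u:\widehat\Lambda\to(\Z/m)^4/\Delta.
\]

\begin{lemma}\label{lem:weights}
For a suitable orientation of $F$, we have $\rho_u(F)=u^{-1}q$ and $\rho_u(F')=uq'$, where $q$ and $q'$ do not depend on $u$.
\end{lemma}

\begin{proof}
The annulus $a\times[0,1]\subset V_u$, suitably oriented, is dual to a class with boundary values $q=(1,1,0,0)$. Its preimage closes up in $Z$ to the suspension of $\{z_2=0\}$. This sphere links $\widetilde\gamma_u$ exactly $u$ times in $S^4$, so it represents $uF$. Thus $\rho_u(F)=u^{-1}q$.

Let $x,y\in H^2(V_u)$ have pullbacks $\tilde x,\tilde y\in\Lambda$ and boundary values $(x_i),(y_i)$. Their rational intersection number is $\tilde x\cdot\tilde y/m$. Modulo $\Z$ and up to sign, it is the linking pairing of their boundary values. The self-linking of $a$ is $\pm1/m$, so
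\[
\tilde x\cdot\tilde y\equiv\varepsilon(x_1y_1-x_2y_2-x_3y_3+x_4y_4)\pmod m
\]
for a sign $\varepsilon$ independent of $u$. Give $(\Z/m)^4$ the form on the right. Taking $y\in H^2(G)$ shows that $\rho_u$ takes values in $\Delta^\perp/\Delta$, and the formula says that $\rho_u$ preserves the forms.

The classes $q$ and $q'=\varepsilon(1,0,1,0)$ are a basis of $\Delta^\perp/\Delta$ with $q^2=q'^2=0$ and $q\cdot q'=1$. As $m$ is odd, the equations $F\cdot F'=1$ and $F'^2=0$ force $\rho_u(F')=uq'$.
\end{proof}

The next proof follows the method of Hambleton--Kreck \cite{HK88} and Kreck \cite{Kre99}; compare Wilczy\'nski's work on pseudofree actions \cite{Wil94}.

\begin{proposition}\label{prop:closedhomeo}
If $u'/u$ is a square in $(\Z/m)^\times$, then $Y_u$ and $Y_{u'}$ are smoothly $s$-cobordant and homeomorphic.
\end{proposition}

\begin{proof}
Write $V=V_u$ and $V'=V_{u'}$. It suffices to find a smooth $s$-cobordism from $V$ to $V'$ that is a product on the boundary. Since $G$ is finite, it is then a topological product \cite[Theorem 7.1A]{FQ90}, and regluing the boundary components gives both assertions.

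\emph{Step 1: an isometry.} Choose an odd integer $\alpha$ with $u'\equiv\alpha^2u\pmod m$, and integers $\beta,\delta$ with $\alpha\delta-2m\beta=1$. Define
\begin{align*}
AF&=\alpha^2F+2mF'+2\alpha E,\\
AF'&=2m\beta^2F+\delta^2F'+2\beta\delta E,\\
Ae_g&=e_g+2\alpha\beta F+2\delta F'+4\beta E.
\end{align*}
Using $E^2=-m$ and $E\cdot e_g=-1$, one checks that $A$ is a $G$-equivariant isometry of $\Lambda$. On $\widehat\Lambda$ it multiplies $F$ by $\alpha^2$ and $F'$ by $\alpha^{-2}$. By Lemma \ref{lem:weights},
\begin{equation}\label{eq:match}
\rho_{u'}\circ A=\rho_u.
\end{equation}

\emph{Step 2: a common $2$-type.} Let
\[
P=\CP^\infty\times\CP^\infty\times\bigl(EG\times_G(\CP^\infty)^m\bigr),
\]
where $G$ permutes the $m$ factors cyclically. Let $D=V\cup_\partial-V'$, with $G$-cover $\widetilde D=\widetilde V\cup_\partial-\widetilde V'$. Lift $F,F'$ to $H^2(V)$. By \eqref{eq:match}, $AF$ and $AF'$ have lifts to $H^2(V')$ with the same boundary values. These glue to two classes in $H^2(D)$. For a fixed $g$, the classes $e_g$ and $Ae_g$ glue to a class in $H^2(\widetilde D)$. These three classes define a map $f:D\to P$. Its restrictions to $V$ and $V'$ induce isomorphisms on $\pi_1$ and on $H^2$ of the universal covers, and hence on $\pi_2$.

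We claim that $f_*[D]=0$. Since $A$ is an isometry, every product of two classes in $H^2(\widetilde P)$ evaluates to zero on $[\widetilde D]$. So $[\widetilde D]$ maps to zero in $H_4(\widetilde P)$, and $mf_*[D]=0$. The groups $H_j(\widetilde P)$ are permutation modules, and vanish for odd $j$. Finite cyclic groups have no homology in positive even degrees. So in the spectral sequence $H_i(G;H_j(\widetilde P))\Rightarrow H_{i+j}(P)$, the only non-zero term of total degree $4$ is the free abelian group $H_0(G;H_4(\widetilde P))$. The differentials into it come from torsion groups and vanish. Thus $H_4(P)$ is torsion-free, and the claim follows.

\emph{Step 3: a bordism.} Let $c\in H^2(P)$ be the transfer of the generator of one of the permuted factors. The class $f^*c$ pulls back to the characteristic classes $E$ on $\widetilde V$ and $AE$ on $\widetilde V'$. Hence it reduces to $w_2$ on $\widetilde D$, and so on $D$, because $m$ is odd.

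Let $B=P\times BSpin\to BSO$ be the structure consisting of a map to $P$ and a spin$^c$ structure whose determinant is the pullback of $c$. Then $D$ defines a class in the bordism group $\Omega_4^B$. After inverting $2$, this group is detected by the signature and the fundamental class in $H_4(P)$. Both vanish for $D$, so $[D]$ is $2$-primary torsion.

The transfer to a cover of odd degree is injective on $2$-primary torsion. On $\widetilde P\simeq(\CP^\infty)^{m+2}$ the class $c$ is primitive, so the target of the transfer is $\Omega_4^{Spin^c}((\CP^\infty)^{m+1})$. This is torsion-free by the Atiyah--Hirzebruch spectral sequence, because the spin$^c$ bordism groups in degrees $0,\dots,4$ are $\Z,0,\Z,0,\Z^2$. Therefore $[D]=0$. We obtain a connected $B$-cobordism $U$ from $V$ to $V'$ that is a product on the boundary. After surgery on circles, $\pi_1(U)=G$.

\emph{Step 4: surgery.} The map $V\to B$ is $3$-connected, since $\pi_3(B)=0$. For $i\geq4$ and any local coefficients, $H^i(U,V)\cong H_{5-i}(U,V')=0$. By obstruction theory, $U\to B$ factors up to homotopy through a retraction $U\to V$ that is the projection on $\partial V\times[0,1]$. This gives a degree one normal map $U\to V\times[0,1]$.

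Its restriction $\phi:V'\to V$ is the identity on the boundary and an isomorphism on $\pi_1$ and $\pi_2$. It is also an isomorphism on $H_3$ of the universal covers, which is generated by the boundary spheres subject to one relation. So $\phi$ is a homotopy equivalence. By duality, its Whitehead torsion satisfies $\tau(\phi)=-\overline{\tau(\phi)}$. The Whitehead group of a finite cyclic group is torsion-free with trivial involution \cite{Oli88}, so $\phi$ is simple.

The surgery obstruction of $U\to V\times[0,1]$ thus lies in $L_5^s(\Z[G])$, which vanishes for groups of odd order \cite{Bak75}. Surgery in the interior of the $5$-manifold $U$ \cite{Wal99} now produces the required $s$-cobordism.
\end{proof}

\subsection{Obstructing diffeomorphisms}
The following descent is modeled on Noether's argument for plane Cremona transformations, with the adjunction inequality as its smooth input (cf.\ \cite{FM88}).

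\begin{lemma}\label{lem:descent}
Let $v\in\Lambda^G$ be a primitive class of square zero that is represented by a smoothly embedded sphere in $Z$. Then its image in $\widehat\Lambda$ is $\pm2^jF$ or $\pm2^jF'$ for some $j\in\Z$.
\end{lemma}

\begin{proof}
The classes $e_g$, $F-e_g$ and
\[
\Theta=F'+\tfrac{m-1}{2}F-E
\]
are represented by spheres of square $-1$. For $\Theta$, tube the graph of a map $S^2\to S^2$ of degree $(m-1)/2$ to the exceptional spheres. The class $F'-F$ is represented by a sphere of square $-2$. The product of the reflections in the $m$ orthogonal classes $e_g$ acts on $\Lambda^G$ as the reflection in $E$. Likewise the classes $F-e_g$ give the reflection in $mF-E$. So the reflections of $\Lambda^G$ in
\begin{equation}\label{eq:roots}
E,\qquad mF-E,\qquad F'-F,\qquad\Theta
\end{equation}
are induced by diffeomorphisms of $Z$. On $\widehat\Lambda$, the first two act trivially, the third exchanges $F$ and $F'$, and the fourth exchanges $F$ and $2F'$. It suffices to show that these reflections carry $\pm v$ to $F$.

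The class $\eta=mF+2F'-E$ has positive square and pairs positively with $F$ and with the classes in \eqref{eq:roots}. Change the sign of $v$ so that $v\cdot\eta>0$. The reflections preserve the cone containing $\eta$, so we may assume that $v$ minimizes the positive integer $v\cdot\eta$ in its orbit. Then $v$ pairs non-negatively with the classes in \eqref{eq:roots}. Writing $v=xF+yF'-zE$, we have
\[
x\geq y\geq z\geq0,\qquad 2x+(m-1)y\geq2mz,\qquad 2xy=mz^2.
\]
Add a trivial handle to the sphere and apply Theorem \ref{thm:adj} with $K_Z=-2F-2F'+E$. This gives $2x+2y\geq mz$.

Suppose that $y>0$, and put $\xi=z/y\in[0,1]$. Then $2x/y=m\xi^2$, and the inequalities give
\[
m\xi^2\geq2,\qquad m(1-\xi)^2\geq1,\qquad m\xi(1-\xi)\leq2.
\]
Both $\xi$ and $1-\xi$ are at least $m^{-1/2}$, and one is at least $1/2$. So $m\xi(1-\xi)\geq\sqrt m/2>2$, a contradiction. Hence $y=z=0$, and $v=F$ because $v$ is primitive.
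\end{proof}

\begin{proposition}\label{prop:closeddiffeo}
If $Y_u$ and $Y_{u'}$ are diffeomorphic, then $\lambda^3u'\equiv\pm2^ju\pmod m$ for some unit $\lambda$ and some $j\in\Z$.
\end{proposition}

\begin{proof}
A diffeomorphism $\psi:Y_u\to Y_{u'}$ preserves orientation, since both signatures are $-1$. The induced automorphism of $\pi$ preserves the torsion subgroup $G$. It acts on $G$ by a unit $\lambda$, and on $H_1(\pi/G)=\Z s\oplus\Z t$ by a matrix $\Psi\in GL_2(\Z)$.

Let $\widetilde Y_{u'}$ be the cover given by the projection $\pi\to G$, and let $\widetilde Y_u$ be its pullback under $\psi$. Both defining homomorphisms are injective on $G$. So the covers are obtained from $\widetilde V_{u'}$ and $\widetilde V_u$ by identifying boundary spheres in pairs. Each is diffeomorphic to $Z\#2(S^1\times S^3)$ and has second homology $\Lambda$. The lift $\widetilde\psi$ normalizes the deck group, so it acts on $\Lambda^G$ and on $\widehat\Lambda$. We compute $\widetilde\psi_*F\in\widehat\Lambda$ in two ways.

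First, the transfer $H_2(Y_u)\to\Lambda^G$ takes spherical classes to norms. By Hopf's theorem it induces
\[
\tau_u:H_2(\pi)\to\widehat\Lambda,\qquad\text{with}\quad\tau_{u'}\circ\psi_*=\widetilde\psi_*\circ\tau_u.
\]
Since $H_2(G)=H_4(G)=0$ and $\pi/G$ is free, the spectral sequence of $G\to\pi\to\pi/G$ gives natural isomorphisms
\[
H_2(\pi)=G\otimes(\Z s\oplus\Z t),\qquad H_4(\pi)=H_3(G)\otimes(\Z s\oplus\Z t).
\]

The class $a\otimes s$ is represented by the torus $a\times S^1\subset O_u$. A disk in $S^3$ bounded by $\{z_2=0\}$ projects to a chain in $L$ with boundary $ma$ that meets $\gamma_u$ algebraically $u$ times. Taking the product with $S^1$ shows that, in $H_2(O_u)$, the class $m[a\times S^1]$ is $\pm u$ times the meridian sphere. The meridian sphere has transfer $mF$, and it is fixed by the reflection of the double. As $\Lambda$ is torsion-free,
\begin{equation}\label{eq:tau}
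\tau_u(a\otimes s)=\tau_u(a\otimes t)=\pm uF.
\end{equation}

Over $B\pi$, the manifold $Y_u$ is bordant to the disjoint union of $L\times S^1$, its mirror image, and $\CPb$. So its fundamental class maps to $[L]\otimes(s-t)\in H_4(\pi)$, and the same holds for $Y_{u'}$. The automorphism $\lambda$ of $G$ acts on $H_3(G)$ by $\lambda^2$, so
\[
\Psi(s-t)\equiv\lambda^{-2}(s-t)\pmod m.
\]
Since $\det\Psi=\pm1$, the matrix $\Psi$ acts on $(\Z/m)^2/\langle s-t\rangle$ by $\pm\lambda^2$. Evaluating $\tau_{u'}\psi_*=\widetilde\psi_*\tau_u$ on $a\otimes s$ and using \eqref{eq:tau} gives
\begin{equation}\label{eq:psiF}
\widetilde\psi_*F=\pm\lambda^3u'u^{-1}F\quad\text{in }\widehat\Lambda.
\end{equation}

Second, $\widetilde\psi_*F\in\Lambda^G$ is a primitive class of square zero represented by an embedded sphere in $Z\#2(S^1\times S^3)$. By general position, the sphere misses the two circles $S^1\times\{\mathrm{pt}\}$. Surgery on these circles gives a sphere in $Z$ in the same class. Comparing Lemma \ref{lem:descent} with \eqref{eq:psiF} finishes the proof.
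\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Infinitely many primes split completely in the splitting field of $x^3-2$. These are the primes congruent to $1$ modulo $3$ for which $2$ is a cube, and the smallest is $31$. Let $m$ be a product of $r$ distinct such primes, where $3^r\geq n$. The quotient of $(\Z/m)^\times$ by the cubes is $(\Z/3)^r$, and every element of it is represented by a square. Choose one such representative $u$ for each element. (For $m=31$, take $u=1,9,19$.)

The corresponding PSC manifolds $Y_u$ are mutually homeomorphic and smoothly $s$-cobordant by Proposition \ref{prop:closedhomeo}. Since $-1$ and $2$ are cubes modulo $m$, they are pairwise non-diffeomorphic by Proposition \ref{prop:closeddiffeo}.
\end{proof}

\end{document}
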